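\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\bs}{\mathrm{BS}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\acts}{\curvearrowright}

\begin{document}

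\title[Measure equivalence superrigidity of affine groups]{Measure equivalence superrigidity of affine groups and generalized Baumslag-Solitar groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 2$, any countable group which is measure equivalent to $\Z^n\rtimes \SL_n(\Z)$ is shown to be virtually isomorphic to it.
The same is proved for $\Z^n\rtimes F$, where $F$ is any Zariski dense free subgroup of $\SL_n(\Z)$.
All free mixing actions of these groups are superrigid for orbit equivalence.
For generalized Baumslag-Solitar groups whose modular images are strongly irreducible and proximal, the rank and the matrix-valued modular homomorphism are shown to be respected by every coupling.
No integrability is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-int}

By the theorem of Ornstein and Weiss \cite{ow}, all infinite amenable groups look alike from the viewpoint of orbit equivalence.
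For a group with an infinite amenable normal subgroup, one therefore expects orbit equivalence to detect the quotient by that subgroup and little else.
The rigidity theorems for such groups due to Zimmer \cite{zim-lie} and Monod-Shalom \cite{ms} are of this kind; see \cite{furman-survey} for background.
Kida \cite{kida-bs} found that one more piece of information survives for the Baumslag-Solitar groups $\bs(p,q)$.
The absolute value of the modular homomorphism, which records how the commensurated cyclic subgroup is stretched, gives an invariant of their actions.
He left open whether the groups themselves are measure equivalent.
Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel \cite{gpttw} recently settled this problem by showing that finite graphs of infinite cyclic groups produce only three measure equivalence classes.
In this paper, we replace $\Z$ with $\Z^n$, $n\geq 2$, and find the opposite extreme.

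Discrete groups are assumed countable.
Following \cite{kida-bs}, we abbreviate ``essentially free and finite-measure-preserving'' to {\it f.f.m.p.}

\begin{defn}
Two ergodic f.f.m.p.\ actions of discrete groups are {\it weakly orbit equivalent (WOE)} if their orbit equivalence relations become isomorphic on suitable subsets of positive measure.
Two discrete groups are {\it measure equivalent (ME)} if they admit such a pair of actions.
They are {\it virtually isomorphic} if, after division by finite normal subgroups, they have isomorphic subgroups of finite index.
A discrete group is {\it ME superrigid} if every discrete group ME to it is virtually isomorphic to it.
\end{defn}

We call a subgroup of $\GL_n(\Z)$ {\it Zariski dense} if its Zariski closure contains $\SL_n$.
For $n=2$, this just means that it is non-amenable.
Our main result is the following:

\begin{thm}\label{thm-main}
Let $n\geq 2$, and let $\Lambda$ be a Zariski dense subgroup of $\GL_n(\Z)$ which is either virtually free or of finite index.
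Then $\Z^n\rtimes \Lambda$ is ME superrigid.
\end{thm}

The theorem applies to $\Z^n\rtimes \SL_n(\Z)$ for every $n\geq 2$, and to $\Z^2\rtimes \Lambda$ for every non-amenable subgroup $\Lambda$ of $\GL_2(\Z)$.
Earlier examples of ME superrigid groups include mapping class groups \cite{kida-mcg}, outer automorphism groups of free groups \cite{gh} and Higman groups on at least five generators \cite{hh}.
Ours appear to be the first with an infinite amenable normal subgroup.
When $\Lambda$ is a free group, both $\Z^n$ and $\Lambda$ have very large ME classes, and the rigidity comes entirely from the action of one on the other.

Most of our arguments need less than Zariski density.
A subgroup of $\GL_n(\R)$ is said to be {\it i-p} if $n\geq 2$, it is strongly irreducible, and it contains a proximal element (see Section \ref{subsec-groups}).
Zariski dense subgroups are i-p \cite{gm}.

\begin{thm}\label{thm-str}
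Let $\Lambda$ be an i-p subgroup of $\GL_n(\Z)$, and let $\Delta$ be a discrete group ME to $\Z^n\rtimes \Lambda$.
Then $\Delta$ has a finite normal subgroup $F$ such that $\Delta/F$ contains a normal subgroup $M\simeq \Z^n$ equal to its own centralizer.
If $\Lambda$ is Zariski dense, then the image of $\Delta$ in $\aut(M)\simeq \GL_n(\Z)$ is commensurable with a conjugate of $\Lambda$ in $\GL_n(\Q)$.
\end{thm}

\begin{cor}\label{cor-class}
Let $\Lambda<\GL_n(\Z)$ and $\Lambda'<\GL_{n'}(\Z)$ be Zariski dense, with $n, n'\geq 2$.
Then $\Z^n\rtimes \Lambda$ and $\Z^{n'}\rtimes \Lambda'$ are ME if and only if $n=n'$ and $\Lambda'$ is commensurable with a conjugate of $\Lambda$ in $\GL_n(\Q)$.
\end{cor}

A {\it generalized Baumslag-Solitar group of rank $n$} is the fundamental group $\Gamma$ of a finite graph of groups all of whose vertex and edge groups are isomorphic to $\Z^n$.
Conjugation on finite index subgroups of a vertex group defines the {\it modular homomorphism} $\m\colon \Gamma \to \GL_n(\Q)$.
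The groups $\Z^n\rtimes \Lambda$ with $\Lambda$ free of finite rank are examples, so that this class contains ME superrigid groups in every rank $n\geq 2$.
For general members of the class, we prove a matrix-valued counterpart of \cite[Theorems 1.2 and 7.3]{kida-bs}.
Given an ergodic f.f.m.p.\ action $\Gamma \acts (X,\mu)$, let $\Gamma$ act on $X\times \GL_n(\R)$ by $\gamma(x,h)=(\gamma x, \m(\gamma)h)$.
Right multiplication gives an action of $\GL_n(\R)$ on the space of ergodic components, which we call the {\it associated $\GL_n(\R)$-space}.
It takes the place of Kida's associated flow.

\begin{thm}\label{thm-gbs}
Let $\Gamma$ and $\Gamma'$ be generalized Baumslag-Solitar groups of ranks $n$ and $n'$ whose modular homomorphisms $\m$ and $\m'$ have i-p images.
Let $\Sigma$ be a $(\Gamma, \Gamma')$-coupling.
Then $n=n'$, and there exists a Borel map $\Phi \colon \Sigma \to \GL_n(\R)$ with
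\[\Phi((\gamma, \gamma')x)=\m'(\gamma')\Phi(x)\m(\gamma)^{-1}\]
for any $\gamma \in \Gamma$, $\gamma'\in \Gamma'$ and a.e.\ $x\in \Sigma$.
Consequently, WOE actions of $\Gamma$ and $\Gamma'$ have isomorphic associated $\GL_n(\R)$-spaces.
\end{thm}

For Baumslag-Solitar groups, ergodicity assumptions on the cyclic subgroups allow one to recover the group from an action, among actions of the same kind (\cite[Theorem 1.4]{kida-bs}, \cite{hr}).
In higher rank we recover the action itself, with no assumption on the other side.

\begin{thm}\label{thm-oe}
Let $\Lambda$ be an i-p subgroup of $\GL_n(\Z)$, and set $\Gamma =\Z^n\rtimes \Lambda$.
Let $\Gamma \acts (X,\mu)$ be an f.f.m.p.\ action whose restriction to $\Z^n$ is weakly mixing.
Suppose that it is WOE to an ergodic f.f.m.p.\ action $\Delta \acts (Y,\nu)$ of a discrete group.
Then there exist a finite normal subgroup $F$ of $\Delta$ and an embedding of $\Gamma$ into $\Delta/F$ as a finite index subgroup such that $\Delta/F\acts Y/F$ is induced from $\Gamma \acts X$.
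\end{thm}

This covers every free mixing action of $\Gamma$.
Superrigidity of its Bernoulli actions is a case of Popa's theorem \cite{popa}, and profinite actions are treated by Ioana \cite{ioana}.

All these results come from Theorem \ref{thm-lin}.
It says that a suitable affine cocycle, once restricted to the translation subgroup $\R^n$, is a linear map plus a coboundary.
For an integrable cocycle, a linear approximation is provided by the ergodic theorem, as in Austin's work \cite{austin}.
For quasi-isometries of these groups, studied by Whyte \cite{whyte}, one has uniform bounds.
Neither is available to us, and we use only the {\it direction} of the cocycle.
We first symmetrize the cocycle.
Wherever the symmetrized cocycle is large, a boundary map forces it to send segments in certain directions to segments in prescribed directions.
Closing $n+1$ such segments into a polygon shows that the remaining ambiguity, a sign, is common to all directions.
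The spectral measure of this sign then gives an invariant measure on a projective space, which cannot exist.
The last step is modeled on Burger's proof of relative property (T) \cite{burger}.
The passage from self-couplings to an arbitrary group follows the scheme of Furman \cite{furman-mer} (see also \cite{bfs} and \cite[Section 4]{kida-bs}).

The paper is arranged as follows.
Section \ref{sec-pre} collects facts on the groups, couplings and tight cocycles.
In Section \ref{sec-bdry}, we construct boundary maps, and in Section \ref{sec-lin}, we prove the linearization theorem.
Theorem \ref{thm-gbs} is deduced in Section \ref{sec-red}.
Section \ref{sec-unk} describes a coupling with an arbitrary group, and Section \ref{sec-sr} contains the proofs of Theorems \ref{thm-main}, \ref{thm-str} and \ref{thm-oe}.
Appendix \ref{app} provides a vanishing result, needed only for finite index subgroups of $\GL_n(\Z)$ with $n\geq 3$.

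\section{Groups, couplings and cocycles}\label{sec-pre}

Locally compact groups are second countable, measure spaces are standard, and maps are Borel.
We write ``p.m.p.'' for ``probability-measure-preserving''.
An identity involving group elements and points of a measure space is meant to hold almost everywhere, for each choice of the group elements.
The letters $V$ and $W$ denote finite-dimensional real vector spaces with fixed Euclidean norms.
We often use the following form of Poincar\'e recurrence: if $T$ preserves a finite measure and $f$ is a $W$-valued function such that $f\circ T-f$ is $T$-invariant, then $f\circ T=f$.

\subsection{The groups}\label{subsec-groups}

A subgroup of $\GL(W)$ is {\it strongly irreducible} if none of its finite index subgroups preserves a non-zero proper subspace.
An element $g$ is {\it proximal} if it has an algebraically simple eigenvalue $\lambda$ whose modulus exceeds those of all other eigenvalues.
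Then $\lambda^{-k}g^k$ converges to a projection of rank one, whose image and kernel are the {\it attracting line} and the {\it repelling hyperplane} of $g$.
Being i-p passes to finite index subgroups.

Let $\Gamma$ be a generalized Baumslag-Solitar group of rank $n$.
It acts on its Bass-Serre tree $T$, which is locally finite, without inversions and with finitely many orbits.
Let $H$ be the closure of its image in $\aut(T)$.
The vertex stabilizers in $\Gamma$ are abelian and mutually commensurable, so that $\m$ is trivial on each of them.
Hence $\m$ extends to a homomorphism $\rho\colon H\to \m(\Gamma)$ which is trivial on the vertex stabilizers in $H$.
The natural map $\Gamma \to H$ lifts to an embedding of $\Gamma$ as a cocompact lattice in $\R^n\rtimes_\rho H$ (\cite[Proposition 4.4]{cv}).

\begin{defn}\label{defn-adm}
We call a locally compact group $G=V\rtimes_\rho H$ with $V=\R^n$, together with a lattice $\Gamma$ in it, {\it admissible} in the following two cases:
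\begin{enumerate}
\item[(I)] $H$ is a torsion-free i-p subgroup of $\GL_n(\Z)$, $\rho$ is the inclusion, and $\Gamma=\Z^n\rtimes H$.
\item[(II)] $\Gamma$ is a generalized Baumslag-Solitar group of rank $n$ such that $\m(\Gamma)$ is i-p, and $H$, $\rho$ are as above.
\end{enumerate}
We regard $\rho$ as a homomorphism from $G$.
In both cases, it has open kernel and $\rho(G)=\rho(\Gamma)$.
\end{defn}

\subsection{Couplings}

We refer to \cite[Appendix A]{bfs} for this subsection.
Let $G$ and $G'$ be unimodular locally compact groups.
A {\it $(G, G')$-coupling} is a non-zero $\sigma$-finite measure space $(\Omega, m)$ with a measure-preserving action of $G\times G'$ which is isomorphic to $G\times Y$ as a $G$-space and to $G'\times X$ as a $G'$-space.
Here $X$ and $Y$ have finite measure, and the groups carry Haar measures and act by left multiplication.
A {\it trivialization} $\Omega=G'\times X$ gives a measure-preserving action of $G$ on $X$ and a cocycle $\alpha\colon G\times X\to G'$ through the formula
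\[g(h,x)=(h\alpha(g,x)^{-1}, gx).\]
Any cocycle cohomologous to $\alpha$ arises from another trivialization.
Since $L^2(\Omega)$ is a multiple of the regular representation of $G$, we have
\begin{equation}\label{eq-proper}
m(gE\cap E')\to 0\quad \text{as } g\to \infty \text{ in } G
\end{equation}
for any sets $E$, $E'$ of finite measure, and similarly for $G'$.

If $\Gamma$ is a lattice in $G$, then a $(G, G')$-coupling is also a $(\Gamma, G')$-coupling.
Conversely, a $(\Gamma, G')$-coupling $\Sigma$ induces the $(G, G')$-coupling $G\times_\Gamma \Sigma$.
Two discrete groups are ME if and only if they have a coupling, which can then be chosen ergodic.
If $\Gamma \acts X$ and $\Delta \acts Y$ are WOE, then there is a $(\Gamma, \Delta)$-coupling $\Sigma$ with $\Sigma/\Delta\simeq X$ and $\Sigma/\Gamma\simeq Y$ (see \cite[Section 2]{furman-mer} and \cite[Section 3]{furman-oer}).

\subsection{Tight cocycles}

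A family $\{f_i\}$ of $W$-valued functions on a probability space $(X,\mu)$ is {\it tight} if $\sup_i\mu(|f_i|>R)\to 0$ as $R\to \infty$.
A cocycle $c\colon G\times X\to W$ into the additive group $W$ is tight if the family $\{c(g,\cdot)\}_{g\in G}$ is.
Coboundaries over a p.m.p.\ action are tight.
The next two lemmas are essentially due to Moore-Schmidt \cite{mosc} and Aaronson-Weiss \cite{aw}.

\begin{lem}\label{lem-tight}
Let $G\acts (X,\mu)$ be a p.m.p.\ action of a locally compact group.
Then any tight cocycle $c\colon G\times X\to W$ is of the form $c(g,x)=f(gx)-f(x)$.
\end{lem}

\begin{proof}
Let $G$ act on $X\times W$ by $g(x,w)=(gx, w+c(g,x))$.
Fix an invariant set $X_0\subset X$ of positive measure, and let $\xi_0\in L^2(X\times W)$ be the indicator function of the product of $X_0$ with a large ball.
By tightness, $\inf_g\langle g\xi_0, \xi_0\rangle>0$.
The vector $\xi$ of least norm in the closed convex hull of $G\xi_0$ is therefore non-zero and invariant.
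On the invariant subset of $X_0$ where $\xi(x,\cdot)\neq 0$, define $f(x)$ as the coordinatewise least median of the finite measure $|\xi(x,w)|^2dw$.
We then have $f(gx)=f(x)+c(g,x)$ there.
An exhaustion argument finishes the proof.
\end{proof}

The unitary representation in this proof is measurable, and hence continuous, whether or not $c$ is tight.
It follows that $g\mapsto c(g,\cdot)$ is continuous in measure.
In particular, $\{c(g,\cdot)\}_{g\in K}$ is always tight for a compact subset $K$ of $G$.

\begin{lem}\label{lem-sym}
Let $N\acts (X,\mu)$ be a p.m.p.\ action of a discrete amenable group, let $x\mapsto z(x)$ be an $N$-invariant map onto a probability space $Z$, and let $c\colon N\times X\to W$ be a cocycle.
Suppose that the cocycle $c(a,x)-c(a,x')$ on the relative product $X\times_ZX$ is tight.
Then there is a Borel field of homomorphisms $\ell_z\colon N\to W$ such that $c(a,x)-\ell_{z(x)}(a)$ is tight.
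\end{lem}

\begin{proof}
We may assume $W=\R$.
Let $\{\mu_z\}$ be the disintegration of $\mu$ over $Z$.
By Lemma \ref{lem-tight}, $c(a,x)-c(a,x')$ is a coboundary, and hence is tight with respect to $\mu_z\times \mu_z$ for a.e.\ $z$.
Let $q_z(a)$ be the least median of $c(a,\cdot)$ with respect to $\mu_z$.
The inequality
\[\mu_z(|c(a,x)-q_z(a)|>R)\leq 2(\mu_z\times \mu_z)(|c(a,x)-c(a,x')|>R)\]
shows that $c-q_z$ is tight with respect to $\mu_z$.
If $R$ makes the left hand side less than $1/3$ for all $a$, then the cocycle identity gives $|q_z(aa')-q_z(a)-q_z(a')|\leq 3R$.
Thus $q_z$ is a quasi-morphism.
Since $N$ is amenable, $\ell_z(a)=\lim_k q_z(a^k)/k$ is a homomorphism at bounded distance from $q_z$.
Hence $c-\ell_z$ is tight with respect to $\mu_z$ for a.e.\ $z$, and we conclude by dominated convergence.
\end{proof}

\section{Boundary maps}\label{sec-bdry}

We adapt the arguments of Furstenberg \cite{furstenberg} and Guivarc'h-Raugi \cite{gr} on random matrix products to cocycles coming from couplings.
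Related results for Zariski dense cocycles are found in \cite{bf}.

\begin{defn}
Let $\Gamma \acts (X,\mu)$ be a p.m.p.\ action of a discrete group, and let $\Lambda$ be a countable group.
A cocycle $\sigma\colon \Gamma \times X\to \Lambda$ is {\it fully recurrent} if for any $g\in \Lambda$, any $E\subset X$ and a.e.\ $x\in E$, there are infinitely many $k\geq 1$ for which some $\gamma \in \Gamma$ satisfies $\gamma x\in E$ and $\sigma(\gamma,x)=g^{-k}$.
\end{defn}

A surjective homomorphism $\Gamma \to \Lambda$ is fully recurrent over any p.m.p.\ action, by Poincar\'e recurrence.
Let $\sigma$ be fully recurrent, and let $F$ be a map from $X$ into a separable metric space.
Applying the definition to the preimages of a countable base, we find, for a.e.\ $x$ and any $g\in \Lambda$, sequences $\gamma_i\in \Gamma$ and $k_i\to \infty$ with
\begin{equation}\label{eq-rec}
\sigma(\gamma_i,x)=g^{-k_i},\qquad F(\gamma_ix)\to F(x).
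\end{equation}
Throughout this section, $\Lambda$ is a countable i-p subgroup of $\GL(W)$, and $\sigma\colon \Gamma \times X\to \Lambda$ is fully recurrent.
We denote by $\Gr_k(W)$ the space of $k$-dimensional subspaces.

\begin{lem}\label{lem-irr}
Let $0<k<\dim W$.
There is no map $F$, from an invariant set of positive measure into the non-empty finite subsets of $\Gr_k(W)$, with $F(\gamma x)=\sigma(\gamma,x)F(x)$.
In particular, $\Lambda$ preserves no probability measure on $\Gr_k(W)$.
\end{lem}

\begin{proof}
Suppose that $F$ exists.
We may assume that $|F(x)|$ is constant.
Let $g\in \Lambda$ be proximal, with attracting line $l$ and repelling hyperplane $P$.
For a.e.\ $x$, choose $\gamma_i$ and $k_i$ as in \eqref{eq-rec}, so that $g^{-k_i}F(x)\to F(x)$.
After passing to a subsequence, we have a permutation $U\mapsto U'$ of $F(x)$ with $g^{-k_i}U\to U'$.
If $U'\not\subset P$, take $u_i\in g^{-k_i}U$ converging to a vector outside $P$.
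The lines $\R g^{k_i}u_i\subset U$ then converge to $l$, and hence $l\subset U$.
The permutation therefore sends the finite set $\{U\in F(x)\mid l\not\subset U\}$ into its subset $\{U\in F(x)\mid U\subset P\}$, and these two sets are equal.
In other words, every $U\in F(x)$ contains $l$ or is contained in $P$.

We apply this to all conjugates of $g$, and fix a typical $x$ and $U\in F(x)$.
The group $\Lambda$ is covered by the Zariski closed sets $\{h\mid hl\subset U\}$ and $\{h\mid U\subset hP\}$.
Its Zariski identity component $\Lambda^\circ$ is irreducible as a topological space, and thus lies in one of them.
Then either the span of $\Lambda^\circ l$ or $\bigcap_{h\in \Lambda^\circ}hP$ is a non-zero proper $\Lambda^\circ$-invariant subspace.
This contradicts strong irreducibility.

For the last assertion, take $\Gamma=\Lambda$, $X=\Gr_k(W)$, $\sigma(\gamma,x)=\gamma$ and $F(U)=\{U\}$.
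\end{proof}

Fix a probability measure $p$ on $\Gamma$ with full support.
A field $\{\nu_x\}_{x\in X}$ of probability measures on the projective space $\PP(W)$ is {\it stationary} if
\[\nu_x=\sum_{\gamma \in \Gamma}p(\gamma)\,\sigma(\gamma,x)^{-1}\nu_{\gamma x}.\]
The fields form a weak* compact convex set, so that a stationary one exists by the Markov-Kakutani theorem.
A measure on $\PP(W)$ is {\it proper} if it vanishes on every proper projective subspace.
We use the following fact without further mention.
If $g_k\in \GL(W)$, $g_k/\Vert g_k\Vert \to A$, $\nu_k\to \nu$ and $\nu(\PP(\ker A))=0$, then $g_k\nu_k\to A\nu$.
It holds because $g_k\to A$ locally uniformly outside $\PP(\ker A)$.

\begin{lem}\label{lem-proper}
If $\{\nu_x\}$ is stationary, then $\nu_x$ is proper for a.e.\ $x$.
\end{lem}

\begin{proof}
Let $k\geq 1$ be minimal such that $r(x)=\max_{U\in \Gr_k(W)}\nu_x(\PP(U))$ is not a.e.\ zero, and suppose $k<\dim W$.
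Distinct $k$-dimensional subspaces meet in a $\nu_x$-null set.
Hence the set $F(x)$ of maximizers is finite where $r(x)>0$.
Stationarity gives $r(x)\leq \sum_\gamma p(\gamma)r(\gamma x)$, and equality holds because both sides have the same integral.
By strict convexity of $L^2(X)$, the function $r$ is $\Gamma$-invariant.
Stationarity now gives $\sigma(\gamma,x)F(x)\subset F(\gamma x)$ for every $\gamma$, and using $\gamma^{-1}$, we get equality.
This contradicts Lemma \ref{lem-irr}.
\end{proof}

Let $(B,\bP)=(\Gamma, p)^{\mathbb{N}}$.
We write $\omega=(\omega_1,\omega_2,\ldots)$ for a point of $B$, and $S$ for the shift.
The map $(\omega,x)\mapsto (S\omega,\omega_1x)$ preserves $\bP\times \mu$.

\begin{prop}\label{prop-bdry}
There exists a map $\varphi\colon B\times X\to \PP(W)$ with the following properties:
\begin{enumerate}
\item[(i)] We have $\varphi(S\omega,\omega_1x)=\sigma(\omega_1,x)\varphi(\omega,x)$.
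\item[(ii)] For a.e.\ $x$, the law of $\varphi(\cdot,x)$ is proper.
\item[(iii)] If $\{\eta_{\omega,x}\}$ is a field of positive measures on $\PP(W)$ of mass at most $1$ with $\eta_{S\omega,\omega_1x}=\sigma(\omega_1,x)\eta_{\omega,x}$, then $\eta_{\omega,x}$ is a.e.\ concentrated on $\varphi(\omega,x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $x_k=\omega_k\cdots \omega_1x$ and $g_k=\sigma(\omega_k\cdots \omega_1,x)^{-1}$.
Let $\{\nu_x\}$ be any stationary field.
The measures $g_k\nu_{x_k}$ form a martingale.
Its limit $\nu_{\omega,x}$ satisfies the equation in (iii), and $\int \nu_{\omega,x}\,d\bP(\omega)=\nu_x$.
We claim that $\nu_{\omega,x}$ is a.e.\ a Dirac measure.

Put $\nu_x^\gamma=\sigma(\gamma,x)^{-1}\nu_{\gamma x}$, so that $g_{k+1}\nu_{x_{k+1}}=g_k\nu_{x_k}^{\omega_{k+1}}$.
For a continuous function $u$ on $\PP(W)$, orthogonality of the martingale increments gives
\[\sum_k\sum_{\gamma}p(\gamma)\,\bE\,|(g_k\nu^\gamma_{x_k})(u)-(g_k\nu_{x_k})(u)|^2<\infty.\]
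Hence, for a.e.\ $(\omega,x)$, we have $g_k\nu_{x_k}^\gamma\to \nu_{\omega,x}$ for every $\gamma$.
By Poincar\'e recurrence, there is a subsequence along which $\nu_{x_k}^\gamma \to \nu_x^\gamma$ for every $\gamma$.
We may also assume $g_k/\Vert g_k\Vert \to A$.
By Lemma \ref{lem-proper}, it follows that $A\nu_x^\gamma=\nu_{\omega,x}$ for every $\gamma \in \Gamma$.
By irreducibility, there is a proximal element $g\in \Lambda$ whose attracting line $l$ is not contained in $\ker A$.
Applying \eqref{eq-rec} to $F(x)=\nu_x$, we find $\gamma_i$ such that $\nu_x^{\gamma_i}=g^{k_i}\nu_{\gamma_ix}$ converges to $\delta_l$.
Thus $\nu_{\omega,x}=\delta_{Al}$, and the claim is proved.

Choose one stationary field and define $\varphi$ by $\nu_{\omega,x}=\delta_{\varphi(\omega,x)}$.
Properties (i) and (ii) hold.
Given $\eta$ as in (iii), put $\eta'=\eta/2+(1-\Vert \eta\Vert/2)\delta_\varphi$.
This is a field of probability measures satisfying the same equation.
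The field $\nu'_x=\int \eta'_{\omega,x}\,d\bP(\omega)$ is stationary, and $g_k\nu'_{x_k}$ is the conditional expectation of $\eta'_{\omega,x}$ given $\omega_1,\ldots,\omega_k$.
By the claim, $\eta'_{\omega,x}$ is a Dirac measure.
Since it charges $\varphi(\omega,x)$, property (iii) follows.
\end{proof}

\section{Linearization of affine cocycles}\label{sec-lin}

\begin{thm}\label{thm-lin}
Let $G$ be a locally compact group with a closed normal subgroup $V\simeq \R^n$, and let $\rho\colon G\to \GL(V)$ be given by conjugation.
Let $\Gamma$ be a countable subgroup of $G$ such that $\rho(\Gamma)$ is i-p.
Let $G\acts (X,\mu)$ be a p.m.p.\ action, and let $(b,\sigma)\colon G\times X\to W\rtimes \GL(W)$ be a cocycle.
Suppose that
\begin{enumerate}
\item[(a)] $\dim W\geq n$;
\item[(b)] $\sigma(v,x)=1$ for any $v\in V$; and
\item[(c)] the restriction of $\sigma$ to $\Gamma \times X$ is a fully recurrent cocycle into a countable i-p subgroup of $\GL(W)$.
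\end{enumerate}
Then there exist a $V$-invariant map $L\colon X\to \mathrm{Hom}(V,W)$ and a map $f\colon X\to W$ with
\[b(v,x)=L_xv+f(vx)-f(x),\qquad L_{gx}\rho(g)=\sigma(g,x)L_x\]
for any $v\in V$ and $g\in G$.
For a.e.\ $x$, the linear map $L_x$ is zero or invertible.
\end{thm}

We keep this notation throughout the section.
Evaluating the cocycle on both sides of $gv=(\rho(g)v)g$, we obtain $\sigma(g,vx)=\sigma(g,x)$ and
\begin{equation}\label{eq-conj}
b(\rho(g)v,gx)=\sigma(g,x)b(v,x)+b(g,vx)-b(g,x).
\end{equation}
Let $X\to Z$ be the ergodic decomposition for $V$, with conditional measures $\mu_z$.
The group $G$ acts on $Z$, and $\sigma$ descends to a cocycle over $Z$, which still satisfies (c).
Let $G$ act diagonally on the relative product $(Y,\mu_Y)=X\times_ZX$.
We always write $z$ for the image of $y\in Y$ in $Z$.
For $y=(x,x')$, we set
\[d(g,y)=b(g,x)-b(g,x').\]
The restriction of $d$ to $V\times Y$ is a cocycle into $W$, and \eqref{eq-conj} holds for $d$ in place of $b$.
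Most of the work lies in the following:

\begin{prop}\label{prop-tight}
The cocycle $d\colon V\times Y\to W$ is tight.
\end{prop}

\subsection{A cut-off map}

For $j\geq 1$, define $\chi_j\colon [0,\infty)\to [0,1]$ by $\chi_j(r)=0$ for $r\leq e^j$, $\chi_j(r)=j^{-1}\log r-1$ for $e^j\leq r\leq e^{2j}$, and $\chi_j(r)=1$ for $r\geq e^{2j}$.
For non-zero $w\in W$ and $g\in \GL(W)$, we set
\[N_j(w)=\chi_j(|w|)\frac{w}{|w|},\qquad g\ast w=|w|\frac{gw}{|gw|},\]
and set $N_j(0)=g\ast 0=0$.
Uniformly for $(g,u)$ in a compact subset of $\GL(W)\times W$, we have
\begin{equation}\label{eq-cut}
\sup_{w\in W}|N_j(gw+u)-g\ast N_j(w)|\to 0\quad \text{as } j\to \infty.
\end{equation}
Indeed, if $|w|\leq e^{j/2}$, then both terms vanish for large $j$.
Otherwise, the directions of $gw+u$ and $gw$ differ by $O(e^{-j/2})$, and $\chi_j(|gw+u|)-\chi_j(|w|)=O(1/j)$.

\begin{lem}\label{lem-polygon}
Let $\varphi_0,\ldots,\varphi_n$ be unit vectors in $W$, any $n$ of which are linearly independent.
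Then there is a sign $\varepsilon'\in \{\pm 1\}$ with the following property.
For any $\delta>0$, there exists $J$ such that if $j\geq J$ and if $w_0,\ldots,w_n\in W$ satisfy $\sum_iw_i=0$ and $\mathrm{dist}(N_j(w_i),\R\varphi_i)<1/J$ for all $i$, then
\[|\langle N_j(w_0),\varphi_0\rangle-\varepsilon'\langle N_j(w_n),\varphi_n\rangle|\leq \delta.\]
\end{lem}

\begin{proof}
Up to a scalar, there is at most one non-trivial relation $\sum_ic_i\varphi_i=0$, and all of its coefficients are non-zero.
Let $\varepsilon'$ be the sign of $c_0c_n$ if there is such a relation, and $1$ otherwise.
If the assertion fails, then we have counterexamples $(w_i^j)_i$ along a sequence $j\to \infty$, with $\mathrm{dist}(N_j(w_i^j),\R\varphi_i)\to 0$.
Put $M_j=\max_i|w_i^j|>0$.
We may assume that $\chi_j(M_j)\to \kappa$ and $w_i^j/M_j\to u_i$.
We have $\kappa>0$, since otherwise all $N_j(w_i^j)$ would tend to $0$.
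If $u_i\neq 0$, then $N_j(w_i^j)\to \kappa u_i/|u_i|$, and hence $u_i\in \R\varphi_i$.
We can thus write $u_i=c_i\varphi_i$ for every $i$, and $\sum_ic_i\varphi_i=0$ is a non-trivial relation.
It follows that every $c_i$ is non-zero and that $\langle N_j(w_i^j),\varphi_i\rangle \to \kappa c_i/|c_i|$.
This is a contradiction.
\end{proof}

\subsection{Tightness of the symmetrized cocycle}

\begin{proof}[Proof of Proposition \ref{prop-tight}]
Suppose that $d$ is not tight on $V$.
We can then find vectors $v_j\in V$ with
\begin{equation}\label{eq-nontight}
\inf_j\mu_Y(|d(v_j,y)|>2ne^{2j})>0.
\end{equation}
Put $R_j=2j(1+|v_j|)$, and let $\tau_j$ be the probability measure proportional to $dt/|t|$ on $\{t\in \R\mid R_j\leq |t|\leq R_j^2\}$.
If $a\neq 0$ and $r_j=O(|v_j|)$ are real numbers, then the total variation distance between $\tau_j$ and its image under $t\mapsto at+r_j$ tends to $0$.

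In the rest of the proof, $\omega$, $t$ and $y$ are independent with laws $\bP$, $\tau_j$ and $\mu_Y$.
Only the law of $t$ depends on $j$.
For uniformly bounded sequences of random variables, we write $u_j\approx u_j'$ if $\bE|u_j-u_j'|\to 0$.
We will use the implication
\begin{equation}\label{eq-subst}
u_j(\omega,t,y)\approx 0\quad \Longrightarrow \quad u_j(\omega,\,at+r_j,\,g_jy)\approx 0.
\end{equation}
Here $a\neq 0$ and $r_j=O(|v_j|)$ may depend on $\omega$ and on finitely many further independent points of $B$, and $g_j\in G$ may depend on these points and on $t$.
To verify it, we integrate first in $y$, then in $t$, and apply dominated convergence to the remaining variables.

We apply Proposition \ref{prop-bdry} to the homomorphism $\rho|_\Gamma$ over a point, and to $\sigma$ over $Z$.
Choosing unit vectors in the resulting lines, we obtain maps $\theta\colon B\to V$ and $\varphi\colon B\times Z\to W$ with
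\[\rho(\omega_1)\theta(\omega)=a(\omega)\theta(S\omega),\qquad \sigma(\omega_1,z)\ast \varphi(\omega,z)=\varepsilon(\omega,z)\varphi(S\omega,\omega_1z),\]
where $a(\omega)\in \R\setminus \{0\}$ and $\varepsilon(\omega,z)\in \{\pm 1\}$.
We define
\[D_j(\omega,t,y)=N_j(d(t\theta(\omega),y)),\qquad F_j(\omega,t,y)=\langle D_j(\omega,t,y),\varphi(\omega,z)\rangle.\]
Consider \eqref{eq-conj} for $d$, with $g=\omega_1$ and $v=t\theta(\omega)$.
The laws of $\sigma(\omega_1,z)$, $d(\omega_1,vy)$ and $d(\omega_1,y)$ do not depend on $j$.
Hence \eqref{eq-cut} gives
\begin{equation}\label{eq-D}
D_j(S\omega,\,a(\omega)t,\,\omega_1y)\approx \sigma(\omega_1,z)\ast D_j(\omega,t,y).
\end{equation}

\begin{claim}\label{claim-dir}
We have $D_j(\omega,t,y)\approx F_j(\omega,t,y)\varphi(\omega,z)$.
\end{claim}

\begin{proof}
For a continuous function $u$ on $\PP(W)$, let $\tilde{u}$ be the continuous function on $W$ given by $\tilde{u}(w)=|w|u(\R w)$ and $\tilde{u}(0)=0$.
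Define a measure $\eta^j_{\omega,z}$ on $\PP(W)$ of mass at most $1$ by
\[\eta^j_{\omega,z}(u)=\iint \tilde{u}(D_j(\omega,t,y))\,d\tau_j(t)\,d(\mu_z\times \mu_z)(y).\]
Since $\omega_1$ sends $\mu_z$ to $\mu_{\omega_1z}$ and $\tau_j$ is asymptotically invariant under multiplication by $a(\omega)$, relation \eqref{eq-D} shows that
\[\eta^j_{S\omega,\omega_1z}(u)-(\sigma(\omega_1,z)\eta^j_{\omega,z})(u)\to 0\quad \text{in } L^1(B\times Z).\]
Regard $\eta^j$ as an element of the unit ball of the dual of $L^1(B\times Z, C(\PP(W)))$.
Every weak* cluster point of $\{\eta^j\}$ then satisfies the equation in Proposition \ref{prop-bdry} (iii), and is concentrated on the line $\R\varphi(\omega,z)$.
We test $\eta^j$ against the function assigning to $(\omega,z,l)$ the sine of the angle between the lines $l$ and $\R\varphi(\omega,z)$.
The value is $\bE|D_j-F_j\varphi|$, which therefore tends to $0$.
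\end{proof}

Combining the claim with \eqref{eq-D}, we obtain
\begin{equation}\label{eq-F1}
F_j(S\omega,\,a(\omega)t,\,\omega_1y)\approx \varepsilon(\omega,z)F_j(\omega,t,y).
\end{equation}

Let $\omega^0,\ldots,\omega^n$ be independent points of $B$, and put $\theta_i=\theta(\omega^i)$ and $\varphi_i=\varphi(\omega^i,z)$.
By Proposition \ref{prop-bdry} (ii) and assumption (a), almost surely any $n$ of the $\theta_i$ are linearly independent, and so are any $n$ of the $\varphi_i$.
We write $\sum_ia_i\theta_i=0$ with $a_0=1$.
All the $a_i$ are non-zero and depend only on $\omega^0,\ldots,\omega^n$.

\begin{claim}\label{claim-sign}
There is a sign $\varepsilon'$ depending only on $\omega^0,\ldots,\omega^n$ and $z$ with
\[F_j(\omega^0,t,y)\approx -\varepsilon'F_j(\omega^n,-a_nt,y).\]
\end{claim}

\begin{proof}
Put $y_0=y$, $y_{i+1}=(ta_i\theta_i)y_i$ and $w_i=d(ta_i\theta_i,y_i)$ for $0\leq i\leq n$.
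The vectors $ta_i\theta_i$ have sum zero.
Hence $y_{n+1}=y$, and the cocycle identity gives $\sum_iw_i=0$ and $w_n=-d(-ta_n\theta_n,y)$.
By Claim \ref{claim-dir} and \eqref{eq-subst}, we have $\mathrm{dist}(N_j(w_i),\R\varphi_i)\approx 0$ for every $i$.
The law of $(\varphi_0,\ldots,\varphi_n)$ does not depend on $j$.
Lemma \ref{lem-polygon} therefore gives $\langle N_j(w_0),\varphi_0\rangle \approx \varepsilon'\langle N_j(w_n),\varphi_n\rangle$, which is the claim.
\end{proof}

\begin{claim}\label{claim-zero}
We have $F_j\approx 0$.
\end{claim}

\begin{proof}
We now let $V$ act on the first coordinate of $Y$ only, and consider the unitary representation $(U_vF)(x,x')=F(vx,x')$ on $L^2(Y)$.
For a real function $F\in L^2(Y)$, take its spectral measure on $V^*$, remove the atom at $0$, and let $[F]$ be the image in $\PP(V^*)$.
The following properties hold:
\begin{enumerate}
\item[(1)] $\Vert [F]-[F']\Vert \leq (\Vert F\Vert_2+\Vert F'\Vert_2)\Vert F-F'\Vert_2$.
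\item[(2)] $[\varepsilon F]=[F]$ for any function $\varepsilon\colon Z\to \{\pm 1\}$.
\item[(3)] $[F\circ \gamma]=\gamma^{-1}[F]$ for $\gamma \in \Gamma$, where $\Gamma$ acts on $V^*$ by the contragredient of $\rho$.
\item[(4)] If $F(x',x)=-F(x,x')$, then $\Vert [F]\Vert \geq \Vert F\Vert_2^2/2$.
\end{enumerate}
The first three follow from the definition.
As for (4), since $V$ is ergodic on a.e.\ $\mu_z$, the projection of $F$ to the $U$-invariant vectors is $h(x')=\int F(x,x')\,d\mu_z(x)$.
By antisymmetry, $h$ has mean zero on a.e.\ fiber.
Hence the function $h(x')-h(x)$ has squared norm $2\Vert h\Vert_2^2$, and its inner product with $F$ is also $2\Vert h\Vert_2^2$.
Thus $2\Vert h\Vert_2^2\leq \Vert F\Vert_2^2$, and (4) follows from $\Vert [F]\Vert=\Vert F\Vert_2^2-\Vert h\Vert_2^2$.

We set
\[s_j(\omega)=\int [F_j(\omega,t,\cdot)]\,d\tau_j(t),\qquad \bar{s}_j=\int s_j(\omega)\,d\bP(\omega).\]
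Claim \ref{claim-sign}, properties (1), (2) and the asymptotic invariance of $\tau_j$ show that $\bE\Vert s_j(\omega^0)-s_j(\omega^n)\Vert \to 0$.
Since $\omega^0$ and $\omega^n$ are independent, we get $\bE\Vert s_j(\omega)-\bar{s}_j\Vert \to 0$.
In the same way, \eqref{eq-F1} and (1)--(3) give $\bE\Vert \omega_1^{-1}s_j(S\omega)-s_j(\omega)\Vert \to 0$.
It follows that
\[\sum_{\gamma \in \Gamma}p(\gamma)\Vert \gamma^{-1}\bar{s}_j-\bar{s}_j\Vert \to 0.\]
Every weak* cluster point of $\{\bar{s}_j\}$ is thus a $\rho(\Gamma)$-invariant finite measure on $\PP(V^*)=\Gr_{n-1}(V)$, and is zero by Lemma \ref{lem-irr}.
Hence $\Vert \bar{s}_j\Vert \to 0$.
The functions $F_j(\omega,t,\cdot)$ are antisymmetric, and (4) gives $\bE|F_j|^2\leq 2\Vert \bar{s}_j\Vert \to 0$.
\end{proof}

By Claims \ref{claim-dir} and \ref{claim-zero}, we have $D_j\approx 0$.
The probability that $|d(t\theta(\omega),y)|>e^{2j}$ therefore tends to $0$.
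Expand $v_j=\sum_{i=1}^nr_{ij}\theta_i$ in the random basis $\theta_1,\ldots,\theta_n$.
Almost surely $r_{ij}=O(|v_j|)$, and
\[v_j=\sum_{i=1}^n\bigl((t+r_{ij})\theta_i+(-t)\theta_i\bigr).\]
The cocycle identity expresses $d(v_j,y)$ as a sum of $2n$ terms of the form $d((t+r_{ij})\theta_i,uy)$ or $d(-t\theta_i,uy)$, where the vectors $u\in V$ do not depend on $y$.
By \eqref{eq-subst}, each term has norm at most $e^{2j}$ with probability tending to $1$.
This contradicts \eqref{eq-nontight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lin}]
By Proposition \ref{prop-tight}, Lemma \ref{lem-sym} applies to the restriction of $b$ to $\Z^n\subset V$.
Extending the resulting homomorphisms linearly, we obtain a $V$-invariant map $L$ such that the cocycle $b(v,x)-L_xv$ is tight on $\Z^n$.
It is also tight on $[0,1]^n$, and hence on $V$.
Lemma \ref{lem-tight} provides $f$.
For $g\in G$, put $h(x)=b(g,x)+\sigma(g,x)f(x)-f(gx)$.
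Equation \eqref{eq-conj} becomes
\[(L_{gx}\rho(g)-\sigma(g,x)L_x)v=h(vx)-h(x).\]
The left hand side is a $V$-invariant function of $x$, and thus vanishes by Poincar\'e recurrence.
In particular, the field $\ker L_x$ is equivariant under $\rho$, and the field $L_x(V)$ is equivariant under $\sigma$.
By Lemma \ref{lem-irr}, neither is a non-zero proper subspace on a set of positive measure.
The last assertion follows.
\end{proof}

\section{Reduction of a coupling of admissible groups}\label{sec-red}

\begin{thm}\label{thm-red}
Let $G=V\rtimes_\rho H$ and $G'=W\rtimes_{\rho'}H'$ be admissible, and let $\Omega$ be a $(G,G')$-coupling.
Then $\dim V=\dim W$, and there exist a map $\Phi$ from $\Omega$ into the linear isomorphisms $V\to W$ and a map $\Psi\colon \Omega \to W$ such that
\[\Phi((g,g')\xi)=\rho'(g')\Phi(\xi)\rho(g)^{-1},\qquad \Psi((v,w)\xi)=\Psi(\xi)+w-\Phi(\xi)v\]
for any $g\in G$, $g'\in G'$, $v\in V$ and $w\in W$.
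\end{thm}

The statement is symmetric in $G$ and $G'$, as one sees by replacing $(\Phi,\Psi)$ with $(\Phi^{-1},-\Phi^{-1}\Psi)$.
We thus assume $\dim W\geq \dim V$.
Let $\Gamma$ and $\Gamma'$ be the given lattices.
For a trivialization $\Omega=G'\times X$, let $\alpha$ be the associated cocycle, and put $\sigma=\rho'\circ \alpha$.
We normalize the measure $\mu$ on $X$ to be a probability measure.

\begin{lem}\label{lem-fr}
For any trivialization, $\sigma\colon \Gamma \times X\to \rho'(\Gamma')$ is fully recurrent.
\end{lem}

\begin{proof}
Let $K=\ker \rho'$, which is open in $G'$.
Pick $\gamma'\in \Gamma'$ and $E\subset X$.
We apply Poincar\'e recurrence to $\gamma'$ acting on the finite measure space $\Omega/\Gamma$.
For a.e.\ $(h,x)\in K\times E$, there are infinitely many $k\geq 1$ such that for some $\gamma \in \Gamma$, the point
\[(\gamma,(\gamma')^{-k})(h,x)=((\gamma')^{-k}h\alpha(\gamma,x)^{-1},\gamma x)\]
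lies in $K\times E$.
This means that $\gamma x\in E$ and $\sigma(\gamma,x)=\rho'(\gamma')^{-k}$.
\end{proof}

The next lemma says that $V$ is sent into $W$ up to a compact error.
In case (II), it corresponds to \cite[Theorem 5.1]{kida-bs}, and the method goes back to Adams \cite{adams}.

\begin{lem}\label{lem-ell}
There exist a trivialization and a compact subset $C$ of $H'\cap \ker \rho'$ such that for any $v\in V$, the $H'$-coordinate of $\alpha(v,x)$ lies in $C$ for a.e.\ $x$.
\end{lem}

\begin{proof}
Start with any trivialization.
Let $K$ be $\PP(W)$ if $G'$ falls under case (I) of Definition \ref{defn-adm}, and the space of ends of the Bass-Serre tree $T'$ of $\Gamma'$ in case (II).
The group $G'$ acts on $K$ through $H'$.
The group $G$ acts on the weak* compact convex set of fields of probability measures on $K$ by $(g^{-1}\nu)_x=\alpha(g,x)^{-1}\nu_{gx}$.
The set of $V$-fixed fields is non-empty because $V$ is abelian, and is $G$-invariant because $V$ is normal.
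It therefore contains a field $\nu$ fixed by $\sum_\gamma p(\gamma)\gamma^{-1}$.

In case (I), $\nu_x$ lies in the set $\mathcal{P}$ of proper probability measures, by Lemmas \ref{lem-proper} and \ref{lem-fr}.
Suppose that $h_k\in H'$ are distinct and that $\eta_k\to \eta$ in $\mathcal{P}$.
Since $H'<\GL(W)$ is discrete and has determinants $\pm 1$, a subsequence of $h_k/\Vert h_k\Vert$ converges to a singular matrix $A$.
Along it, $h_k\eta_k\to A\eta\notin \mathcal{P}$.
The action of $H'$ on $\mathcal{P}$ is thus properly discontinuous, and it is free because $H'$ is torsion-free.
It has a Borel fundamental domain, so that there is an equivariant map $\mathcal{P}\to H'$.
Let $k(x)$ be the image of $\nu_x$.
The cocycle $k(gx)^{-1}\alpha(g,x)k(x)$ has the required property with $C=\{1\}$.

In case (II), let $\mathcal{P}$ be the set of probability measures on $K$ whose support has at least three points.
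Given $\eta\in \mathcal{P}$, restrict $\eta^3$ to triples of distinct ends, push it forward to their median vertex, and take the center of the finite set of vertices of maximal mass.
Since $H'$ has no inversions, this yields an $H'$-equivariant map from $\mathcal{P}$ into the vertex set.
We note that $\Gamma'$ preserves no probability measure on $K$.
Otherwise it would preserve a vertex or a set of at most two ends.
As the vertex stabilizers are abelian, $\Gamma'$ would then be amenable, which Lemma \ref{lem-irr} rules out.

The choice of $\nu$ gives $\alpha(\gamma,x)^{-1}\supp \nu_{\gamma x}\subset \supp \nu_x$ for all $\gamma \in \Gamma$, and hence equality.
Suppose that the $\Gamma$-invariant set $X_0=\{x\mid \nu_x\notin \mathcal{P}\}$ has positive measure.
Assign to $(h,x)\in G'\times X_0$ the uniform measure on $h\supp \nu_x$.
This map is $\Gamma$-invariant and $G'$-equivariant.
Its integral over $(G'\times X_0)/\Gamma$ is a non-zero $\Gamma'$-invariant finite measure on $K$, a contradiction.
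We thus obtain a map $u$ from $X$ into the vertex set with $u(vx)=\alpha(v,x)u(x)$ for $v\in V$.
Write $u(x)=k(x)u_0(x)$, where $k(x)\in H'$ and $u_0(x)$ belongs to a fixed finite set of representatives of the $H'$-orbits.
The map $u_0$ is $V$-invariant.
The cocycle $k(gx)^{-1}\alpha(g,x)k(x)$ has the required property, where $C$ is the union of the stabilizers of the representatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-red}]
Take the trivialization in Lemma \ref{lem-ell}, and compose $\alpha$ with the natural homomorphism $G'\to W\rtimes \GL(W)$.
By Lemmas \ref{lem-fr} and \ref{lem-ell}, Theorem \ref{thm-lin} applies and gives maps $L$ and $f$.

Suppose that $X_0=\{x\mid L_x=0\}$ has positive measure.
On $X_0$, the $W$-coordinate of $\alpha(v,x)$ is $f(vx)-f(x)$.
Hence there is a compact subset $K_1$ of $G'$ such that, for every $v\in V$, we have $\alpha(v,x)\in K_1$ on a set of measure at least $\mu(X_0)/2$.
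For a compact neighborhood $K_0$ of the identity in $G'$, the measure of $v(K_0\times X)\cap (K_0K_1^{-1}\times X)$ is then bounded away from zero.
This contradicts \eqref{eq-proper}.
Thus $L_x$ is a.e.\ invertible.

We set $\Phi(h,x)=\rho'(h)L_x$ and $\Psi(h,x)=h\cdot f(x)$, where the dot denotes the affine action of $G'$ on $W$.
The equation for $\Phi$ follows from that for $L$.
The equation for $\Psi$ follows from $\alpha(v,x)^{-1}\cdot f(vx)=f(x)-L_xv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gbs}]
Let $G$ and $G'$ be the admissible groups containing $\Gamma$ and $\Gamma'$.
Apply Theorem \ref{thm-red} to $(G\times G')\times_{\Gamma \times \Gamma'}\Sigma$, and call the resulting map $\tilde{\Phi}$.
The function $\rho'(g')^{-1}\tilde{\Phi}([g,g',x])\rho(g)$ on $G\times G'\times \Sigma$ is invariant under left translation by $G\times G'$.
It is therefore a function $\Phi(x)$ of $x$ alone, and this is the desired map.

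Suppose that $\Sigma$ comes from a WOE.
The two associated $\GL_n(\R)$-spaces are the spaces of ergodic components of two actions of $\Gamma \times \Gamma'$ on $\Sigma \times \GL_n(\R)$, in which $(\gamma,\gamma')$ multiplies the second coordinate by $\m(\gamma)$ and by $\m'(\gamma')$, respectively.
The map $(x,h)\mapsto (x,\Phi(x)h)$ intertwines these actions and commutes with right multiplication.
\end{proof}

\section{Couplings with an arbitrary group}\label{sec-unk}

In this section, $\Lambda$ is a torsion-free i-p subgroup of $\GL_n(\Z)$.
We set $V=\R^n$, $G=V\rtimes \Lambda$ and $\bS=\{g\in \GL(V)\mid \det g=\pm 1\}$, and denote by $\rho\colon G\to \Lambda$ the projection.

\begin{thm}\label{thm-unk}
Let $\Delta$ be a discrete group, and let $\Sigma$ be an ergodic $(G,\Delta)$-coupling.
Then there exist a homomorphism $\pi\colon \Delta \to \bS$ with discrete image, a homomorphism $\ell$ from $N=\ker \pi$ into $V$, and maps $\Phi\colon \Sigma \to \bS$ and $\psi\colon \Sigma \to V$ with the following properties:
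\begin{enumerate}
\item[(i)] For $g\in G$ and $\delta \in \Delta$, we have $\Phi((g,\delta)x)=\rho(g)\Phi(x)\pi(\delta)^{-1}$.
\item[(ii)] For $v\in V$ and $a\in N$, we have $\psi((v,a)x)=\psi(x)+\Phi(x)^{-1}v+\ell(a)$.
\item[(iii)] The kernel of $\ell$ is finite, $\ell(N)$ is a lattice in $V$, and $\ell(\delta a\delta^{-1})=\pi(\delta)\ell(a)$ for $\delta \in \Delta$ and $a\in N$.
\item[(iv)] For $\delta \in \Delta$, the function $\beta(\delta,x)=\psi(\delta x)-\pi(\delta)\psi(x)$ is $(G\times N)$-invariant.
\end{enumerate}
\end{thm}

We write $\Sigma=G\times Y$ as a $G$-space, and fix a Borel fundamental domain $\mathcal{F}$ for the action of $\Lambda$ on $\GL(V)$ by left multiplication.
The quotient of $\Sigma^2$ by the diagonal action of $\Delta$ is a $(G,G)$-coupling.
By Theorem \ref{thm-red}, we have $\Delta$-invariant maps $\Phi_2\colon \Sigma^2\to \GL(V)$ and $\Psi_2\colon \Sigma^2\to V$ with
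\begin{equation}\label{eq-two}
\begin{split}
\Phi_2(gx,g'x')&=\rho(g)\Phi_2(x,x')\rho(g')^{-1},\\
\Psi_2(vx,v'x')&=\Psi_2(x,x')+v-\Phi_2(x,x')v'.
\end{split}
\end{equation}

\begin{lem}\label{lem-pi}
There exist a homomorphism $\pi\colon \Delta \to \bS$ and a map $\Phi\colon \Sigma \to \bS$ satisfying {\rm (i)} and $\Phi_2(x,x')=\Phi(x)\Phi(x')^{-1}$.
\end{lem}

\begin{proof}
On $\Sigma^3$, we set
\[D(x_1,x_2,x_3)=\Psi_2(x_1,x_3)-\Psi_2(x_1,x_2)-\Phi_2(x_1,x_2)\Psi_2(x_2,x_3).\]
By \eqref{eq-two}, this is unchanged when $V$ acts on $x_1$ or on $x_2$.
For $i=1,2$, let $s_i\in \Lambda$ be determined by $s_i\Phi_2(x_i,x_3)\in \mathcal{F}$, and put $\tilde{D}(x_1,x_2,x_3)=D(s_1x_1,s_2x_2,x_3)$.
The function $\tilde{D}$ descends to the finite measure space $(Y\times Y\times \Sigma)/\Delta$, on which $V$ acts through the last coordinate.
For $v\in V$, we have
\[\tilde{D}(x_1,x_2,vx_3)-\tilde{D}(x_1,x_2,x_3)=s_1\bigl(\Phi_2(x_1,x_2)\Phi_2(x_2,x_3)-\Phi_2(x_1,x_3)\bigr)v.\]
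The right hand side is $V$-invariant, and hence vanishes by Poincar\'e recurrence.

By Fubini's theorem, there is $x_3$ such that $\Phi=\Phi_2(\cdot,x_3)$ satisfies $\Phi_2(x,x')=\Phi(x)\Phi(x')^{-1}$.
Equation \eqref{eq-two} then gives $\Phi(gx)=\rho(g)\Phi(x)$.
Since $\Phi_2$ is $\Delta$-invariant, $\Phi(\delta x)^{-1}\Phi(x)$ is essentially constant.
Its value $\pi(\delta)$ defines a homomorphism satisfying (i).
The function $\log|\det \Phi|$ descends to $Y$, and Poincar\'e recurrence gives $|\det \pi(\delta)|=1$.
By ergodicity, $|\det \Phi|$ is constant, and we rescale $\Phi$ to make it $1$.
\end{proof}

The space $\Sigma/V=\Lambda \times Y$ carries a measure invariant under $\Lambda \times \Delta$.
Let $\kappa$ be its image under $\Phi$.
For a compact subset $K$ of $\bS$, any $\Lambda$-orbit in $\bS$ meets $K$ in at most $|\Lambda \cap KK^{-1}|$ points.
Thus $\kappa$ is a Radon measure on $\bS$, invariant under $\Lambda$ from the left and under $\pi(\Delta)$ from the right.

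\begin{lem}\label{lem-discrete}
The group $\pi(\Delta)$ is discrete.
\end{lem}

\begin{proof}
Let $Q$ be the closure of $\pi(\Delta)$.
The measure $\kappa$ is right $Q$-invariant.
Using a Borel section, we identify $\bS$ with $\bS/Q\times Q$ as a right $Q$-space.
Then $\kappa$ is equivalent to the product of a probability measure and the Haar measure.
Let $\Delta$ act on $Q$ by right translation through $\pi$, and diagonally on products.
We consider the $\Delta$-equivariant unital positive maps
\[L^\infty(\Delta \times Q)\to L^\infty(\Delta \times \Sigma)\to L^\infty(\Sigma)\to L^\infty(\Sigma/V)\to L^\infty(\bS,\kappa)\to L^\infty(Q).\]
The first is the pull-back under $\Sigma \to \bS\to Q$.
The second is the restriction to the graph of a $\Delta$-equivariant map $\Sigma \to \Delta$.
The third is the average with respect to an invariant mean on $V$.
The fourth is the conditional expectation, and the last is integration over $\bS/Q$.
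The composition is the identity on $L^\infty(Q)$.
Its restriction to $L^\infty(\pi(\Delta)\times Q)$ shows that the translation action of $\pi(\Delta)$ on $Q$ is amenable (see \cite{aeg}).
The same then holds for the action of $\pi(\Delta)\cap Q^\circ$ on the identity component $Q^\circ$.
Zimmer \cite{zim-dense} proved that a connected Lie group on which a countable dense subgroup acts amenably by translation is solvable.
Hence the Lie algebra $\mathfrak{q}$ of $Q$ is solvable.

The group $\pi(\Delta)$ preserves no non-empty finite set $\mathcal{U}$ of non-zero proper subspaces.
Indeed, we could assume that its members have the same dimension, and then $x\mapsto \Phi(x)\mathcal{U}$ would be a $\Lambda$-equivariant map on $\Sigma/\Delta$, against Lemma \ref{lem-irr}.
By the theorems of Lie and Engel, $[\mathfrak{q},\mathfrak{q}]$ has a non-zero common kernel.
This kernel is $\pi(\Delta)$-invariant, and hence $\mathfrak{q}$ is abelian.
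The commutative unital algebra $\mathcal{A}$ generated by $\mathfrak{q}$ is normalized by $\pi(\Delta)$.
Considering the common kernel of its nilradical and the images of its minimal idempotents, we see that $\mathcal{A}$ is a field.

Suppose $\mathcal{A}\simeq \mathbb{C}$, and let $\pm J\in \mathcal{A}$ be the square roots of $-1$.
The map $x\mapsto \pm \Phi(x)J\Phi(x)^{-1}$ on $\Sigma/\Delta$ gives a finite measure on the complex structures of $V$ which is invariant under conjugation by $\Lambda$.
Let $g\in \Lambda$ be proximal.
By Poincar\'e recurrence, some complex structure $J'$ satisfies $g^{k_i}J'g^{-k_i}\to J'$ with $k_i\to \infty$.
Then $J'$ commutes with the rank one projection associated with $g$, which is impossible.
Thus $\mathcal{A}=\R$, and $\mathfrak{q}=0$ because its elements have trace zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-unk}]
For a subset $O$ of $\GL(V)$, put $\Sigma_O=\Phi^{-1}(O)$, which is $(V\times N)$-invariant.
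By Lemma \ref{lem-discrete}, there is a relatively compact open subset $O$ of $\bS$ with $\kappa(O)>0$ whose right translates under $\pi(\Delta)$ are disjoint.
The space $\Sigma_O/V$ has measure $\kappa(O)<\infty$, and $\Sigma_O/N$ embeds in $\Sigma/\Delta$.
Hence $\Sigma_O$ is a $(\Z^n,N)$-coupling, and $N$ is amenable.

For $x=(vs,y)\in G\times Y$ with $v\in V$ and $s\in \Lambda$, put $\psi_0(x)=\Phi(x)^{-1}v$.
This map is $\Lambda$-invariant and satisfies $\psi_0(ux)=\psi_0(x)+\Phi(x)^{-1}u$ for $u\in V$.
By (i), the function $\psi_0(\delta x)-\pi(\delta)\psi_0(x)$ is $G$-invariant for any $\delta \in \Delta$.
In particular, $\psi_0(ax)-\psi_0(x)$ defines a cocycle $c\colon N\times Y\to V$.
By \eqref{eq-two} and Lemma \ref{lem-pi}, the function
\[h(x,x')=\psi_0(x)-\psi_0(x')-\Phi(x)^{-1}\Psi_2(x,x')\]
is $(V\times V)$-invariant.
The space $\Sigma_{\mathcal{F}}/V$ is identified with $Y$ as an $N$-space, so that the restriction of $h$ to $\Sigma_{\mathcal{F}}^2$ is a function on $Y\times Y$.
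For $a\in N$, we have
\[c(a,y)-c(a,y')=h(ay,ay')-h(y,y').\]
By Lemma \ref{lem-sym}, with $Z$ a point, and Lemma \ref{lem-tight}, we can write $c(a,y)=\ell(a)+f(ay)-f(y)$ for a homomorphism $\ell\colon N\to V$ and a map $f\colon Y\to V$.
The map $\psi=\psi_0-f$ satisfies (ii), and the function $\beta(\delta,\cdot)$ in (iv) is $G$-invariant.
For $a\in N$, property (ii) gives
\[\beta(\delta,ay)-\beta(\delta,y)=\ell(\delta a\delta^{-1})-\pi(\delta)\ell(a).\]
Both sides vanish by Poincar\'e recurrence on $Y$.
This proves (iv) and the equation in (iii).

By (ii), the map $\psi$ sends the measure on $\Sigma_O$ to $\kappa(O)$ times the Lebesgue measure.
If $\ell(a)$ stayed bounded for infinitely many $a\in N$, then these elements would send the preimage in $\Sigma_O$ of a ball into that of a larger ball, against \eqref{eq-proper}.
Thus $\ell$ has finite kernel and discrete image.
The preimage in $\Sigma_O$ of a fundamental domain for $\ell(N)$ meets each $N$-orbit in $|\ker \ell|$ points, and hence has finite measure.
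Therefore $\ell(N)$ is a lattice.
\end{proof}

\section{Superrigidity}\label{sec-sr}

\subsection{Measure equivalence}

We use the following consequence of a theorem of Benoist and Quint \cite[Th\'eor\`eme 1.1]{bq}: a non-atomic probability measure on $\SL_n(\R)/\SL_n(\Z)$ which is invariant under a Zariski dense subgroup of $\SL_n(\R)$ is the Haar measure.

\begin{proof}[Proof of Theorem \ref{thm-str}]
Passing to a finite index subgroup, we may assume that $\Lambda$ is torsion-free.
We induce an ergodic $(\Z^n\rtimes \Lambda,\Delta)$-coupling to a $(G,\Delta)$-coupling $\Sigma$, and apply Theorem \ref{thm-unk}.
The groups $F=\ker \ell$ and $M=N/F$ satisfy the first assertion.
For $h\in \bS$, we may replace $(\Phi,\pi,\psi,\ell)$ with $(\Phi h,h^{-1}\pi h,h^{-1}\psi,h^{-1}\ell)$.
We can thus assume that $\ell(N)$ is a scalar multiple of $\Z^n$.
The image of $\Delta$ in $\aut(M)$ is then $\Lambda'=\pi(\Delta)<\GL_n(\Z)$.

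Suppose that $\Lambda$ is Zariski dense.
The map $\Phi$ sends the measure on $\Sigma/\Delta$ to a $\Lambda$-invariant finite measure $\kappa_1$ on $\bS/\Lambda'$, and the measure on $\Sigma/G$ to a $\Lambda'$-invariant finite measure $\kappa_2$ on $\Lambda\backslash \bS$.
Both lift to measures on $\bS$ equivalent to $\kappa$.

Assume first that $\kappa$ has an atom $g$.
Then $g\Lambda'$ has a finite $\Lambda$-orbit, and $\Lambda g$ has a finite $\Lambda'$-orbit.
Hence $\Lambda'$ and $g^{-1}\Lambda g$ are commensurable.
The group $\Lambda \cap g\Lambda'g^{-1}$ is Zariski dense and so spans $M_n(\Q)$ over $\Q$.
Conjugation by $g$ therefore preserves $M_n(\Q)$.
By the Skolem-Noether theorem, $g$ is a scalar multiple of a rational matrix, as required.

Assume next that $\kappa$ has no atom.
The image of $\kappa_1$ in $\bS/\GL_n(\Z)=\SL_n(\R)/\SL_n(\Z)$ is non-atomic, and is thus a multiple of the Haar measure.
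Hence $\kappa$, $\kappa_1$ and $\kappa_2$ are absolutely continuous.
The square root of the density of $\kappa_1$ is a non-zero vector of $L^2(\bS/\Lambda')$ fixed by the unbounded group $\Lambda$.
By Moore's theorem \cite[Chapter 2]{zim-book}, it is fixed by $\SL_n(\R)$, so that $\Lambda'$ is a lattice in $\bS$.
The same argument for $\kappa_2$ now shows that $\Lambda$ is a lattice.
Both groups then have finite index in $\GL_n(\Z)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-class}]
If $\Lambda_1$ has finite index in both $\Lambda'$ and $g^{-1}\Lambda g$ with $g\in \GL_n(\Q)$, then $(\Z^n\cap g^{-1}\Z^n)\rtimes \Lambda_1$ embeds with finite index in both groups.
For the converse, apply Theorem \ref{thm-str} to $\Delta=\Z^{n'}\rtimes \Lambda'$.
A normal subgroup of $\Delta$ meeting $\Z^{n'}$ trivially centralizes it, and hence is trivial.
Thus $F$ is trivial, and $M\cap \Z^{n'}$ is non-zero.
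By irreducibility, this intersection has finite index in $\Z^{n'}$.
Since $M$ centralizes it, we have $M\subset \Z^{n'}$, and equality holds because $M$ is its own centralizer.
The corollary follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\Delta$ be ME to $\Z^n\rtimes \Lambda$, and keep the notation in the proof of Theorem \ref{thm-str}.
The group $\Delta/F$ is an extension of $\Lambda'$ by $\Z^n$, and $\Lambda'$ is commensurable with $g^{-1}\Lambda g$ for some $g\in \GL_n(\Q)$.

Suppose that $\Lambda$ is virtually free.
Choose a free subgroup $\Lambda_1$ of finite index in $\Lambda'\cap g^{-1}\Lambda g$.
The extension splits over $\Lambda_1$.
Hence $(\Z^n\cap g^{-1}\Z^n)\rtimes \Lambda_1$ embeds with finite index in both $\Delta/F$ and $\Z^n\rtimes \Lambda$.

It remains to treat the case where $n\geq 3$ and $\Lambda$ has finite index in $\GL_n(\Z)$.
Then so does $\Lambda'$.
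Put $\Delta_1=\pi^{-1}(\SL_n(\Z))$ and $\Lambda_1=\pi(\Delta_1)$.
Let $Y_0$ be the space of ergodic components for $N\acts Y$, on which $\Lambda_1$ acts.
By Theorem \ref{thm-unk}, $\beta$ is a map from $\Delta_1\times Y_0$ into $V$ with
\[\beta(\delta\delta',y)=\beta(\delta,\delta'y)+\pi(\delta)\beta(\delta',y),\qquad \beta(a,y)=\ell(a)\quad \text{for } a\in N.\]
The difference $\beta(\delta,y)-\beta(\delta,y')$ depends on $\delta$ only through $\pi(\delta)$.
By Proposition \ref{prop-van}, it is equal to $h(\delta y,\delta y')-\pi(\delta)h(y,y')$ for a map $h\colon Y_0^2\to V$.
The uniqueness in that proposition, applied on $Y_0^3$, gives $h(y,y'')=h(y,y')+h(y',y'')$.
We can thus write $h(y,y')=f(y)-f(y')$.
It follows that
\[\beta_0(\delta)=\beta(\delta,y)-f(\delta y)+\pi(\delta)f(y)\]
does not depend on $y$.
This is a crossed homomorphism $\Delta_1\to V$ extending $\ell$.
Rescale it so that $\beta_0(N)=\Z^n$, and compose each coordinate with a $\Q$-linear retraction $\R\to \Q$.
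We obtain a crossed homomorphism $\beta_1\colon \Delta_1\to \Q^n$ whose restriction to $N$ has kernel $F$ and image $\Z^n$.
Since $\Delta_1$ is finitely generated, $k\beta_1$ is integral for some positive integer $k$.
The homomorphism $\delta \mapsto (k\beta_1(\delta),\pi(\delta))$ from $\Delta_1$ into $\Z^n\rtimes \SL_n(\Z)$ has kernel $F$ and an image of finite index.
\end{proof}

\begin{rem}
Let $a, b\in \SL_2(\Z)$ be hyperbolic elements without a common fixed line.
For large $k$, the group $\langle a^k,b^k\rangle$ is a Schottky group, and the Hausdorff dimension of its limit set is positive and tends to $0$ as $k\to \infty$.
By Corollary \ref{cor-class}, the generalized Baumslag-Solitar groups $\Z^2\rtimes \langle a^k,b^k\rangle$ fall into infinitely many ME classes.
\end{rem}

\begin{rem}
In Theorem \ref{thm-main}, ``Zariski dense'' cannot be weakened to ``i-p''.
Let $q_1$ and $q_2$ be integral quadratic forms of signature $(2,1)$, the first isotropic and the second anisotropic over $\Q$.
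Both groups $\Z^3\rtimes \SO(q_i,\Z)$ are lattices in $\R^3\rtimes \SO(2,1)$, while $\SO(q_1,\Z)$ is virtually free and $\SO(q_2,\Z)$ is virtually a closed surface group.
For a Zariski dense group $\Lambda$ not covered by Theorem \ref{thm-main}, we do not determine which extensions can occur in Theorem \ref{thm-str}.
\end{rem}

\subsection{Orbit equivalence}

We use the following lemma of Popa \cite[Proposition 3.6]{popa}: if a cocycle over a p.m.p.\ action with values in a discrete group is a homomorphism on a normal subgroup whose action is weakly mixing, then it is a homomorphism on the whole group.

\begin{proof}[Proof of Theorem \ref{thm-oe}]
Let $\Sigma_0$ be a $(\Gamma,\Delta)$-coupling with $\Sigma_0/\Delta=X$ and $\Sigma_0/\Gamma=Y$.
Let $\Lambda_0$ be a torsion-free subgroup of finite index in $\Lambda$.
Induction from $\Z^n\rtimes \Lambda_0$ gives the $(V\rtimes \Lambda_0,\Delta)$-coupling $\Sigma=V\times_{\Z^n}\Sigma_0$, which is ergodic because $\Z^n$ is ergodic on $X$.
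We apply Theorem \ref{thm-unk}.
Its maps have the form $\Phi([v,x])=\Phi_1(x)$ and $\psi([v,x])=\psi_1(x)+\Phi_1(x)^{-1}v$, where $\Phi_1$ and $\psi_1$ are maps on $\Sigma_0$ with
\[\Phi_1((u,\delta)x)=\Phi_1(x)\pi(\delta)^{-1},\qquad \psi_1((u,a)x)=\psi_1(x)+\Phi_1(x)^{-1}u+\ell(a)\]
for $u\in \Z^n$, $\delta \in \Delta$ and $a\in N$.

The map $X\to \bS/\pi(\Delta)$ induced by $\Phi_1$ is $\Z^n$-invariant, and hence constant.
We can thus realize $X$ as a fundamental domain for $\Delta$ on which $\Phi_1$ takes a single value $g$.
Let $\alpha\colon \Gamma \times X\to \Delta$ be the associated cocycle, so that the action on $X$ is $\gamma \cdot x=(\gamma,\alpha(\gamma,x))x$.
For $u\in \Z^n$, we then have $\alpha(u,x)\in N$ and
\[\psi_1(u\cdot x)=\psi_1(x)+g^{-1}u+\ell(\alpha(u,x)).\]
Modulo $\ell(N)$, the map $\psi_1$ intertwines $\Z^n\acts X$ with an action by rotations on the torus $V/\ell(N)$.
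By weak mixing, it is constant modulo $\ell(N)$.
Moving the points of $X$ by elements of $N$, we can make $\psi_1$ constant on $X$ as well.
Then $\ell(\alpha(u,x))=-g^{-1}u$.

Put $F=\ker \ell$.
We have shown that the cocycle $\bar{\alpha}\colon \Gamma \times X\to \Delta/F$ induced by $\alpha$ is a homomorphism on $\Z^n$.
By Popa's lemma, it is a homomorphism on $\Gamma$.
Its kernel is finite by \eqref{eq-proper}, and hence trivial because $\Gamma$ has no non-trivial finite normal subgroup.
We have $\Sigma_0/F=\Delta/F\times X$, on which $\Gamma$ acts by $\gamma(\delta,x)=(\delta\bar{\alpha}(\gamma)^{-1},\gamma \cdot x)$.
The quotient by $\Gamma$ is $Y/F$, which is therefore the induced action.
Since $Y/F$ has finite measure, $\bar{\alpha}(\Gamma)$ has finite index.
\end{proof}

\begin{rem}
Weak mixing cannot be replaced by ergodicity, for the same reason as in \cite[Section 9]{kida-bs}.
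Let $\lambda$ be a transcendental real number.
The groups $\Gamma$ and $\Delta=\lambda\Z^n\rtimes \Lambda$ are lattices in $\R^n\rtimes \Lambda$.
Their affine actions on $\R^n/\lambda\Z^n$ and on $\R^n/\Z^n$ are f.f.m.p.\ and WOE, and finite index subgroups of the translation subgroups act ergodically.
The conclusion of Theorem \ref{thm-oe} would make these two actions conjugate, through an isomorphism sending $\Z^n$ onto $\lambda\Z^n$.
This is impossible, because the eigenvalues of the translations generate $\exp(2\pi i\lambda^{-1}\Z)$ for the first action and $\exp(2\pi i\lambda\Z)$ for the second.
\end{rem}

\appendix

\section{Twisted cocycles in higher rank}\label{app}

Let a subgroup of $\SL_n(\R)$ act on a probability space $Y$, preserving the measure.
By a {\it twisted cocycle} we mean an $\R^n$-valued map $\beta$ with $\beta(ss',y)=\beta(s,s'y)+s\beta(s',y)$.
We need the following vanishing result with no integrability assumption.

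\begin{prop}\label{prop-van}
Let $n\geq 3$, let $\Lambda$ be a finite index subgroup of $\SL_n(\Z)$, and let $\Lambda \acts Y$ be a p.m.p.\ action.
Then for any twisted cocycle $\beta$, there exists an essentially unique map $f\colon Y\to \R^n$ with $\beta(s,y)=f(sy)-sf(y)$.
\end{prop}

\begin{proof}
If $f(sy)=sf(y)$, then $f=0$ by Lemma \ref{lem-irr}.
This proves uniqueness.

We put $H=\SL_n(\R)$ and first induce $\beta$ to $H$.
Let $\mathcal{E}$ be the set of classes of maps $u\colon H\times Y\to \R^n$ with $u(gs^{-1},sy)=su(g,y)+\beta(s,y)$ for $s\in \Lambda$.
The group $H$ acts on $\mathcal{E}$ by left translation, and a fixed point is exactly a solution $f$.
Fix $u_0\in \mathcal{E}$, and let $X=H\times_\Lambda Y$ be the induced p.m.p.\ action.
Sending $u$ to the function $[g,y]\mapsto g(u-u_0)(g,y)$, we identify $\mathcal{E}$ with the space $L^0(X,\R^n)$ of classes of maps $X\to \R^n$.
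The action becomes
\[(h\bullet f)(hx)=hf(x)+b(h,x)\]
for a twisted cocycle $b\colon H\times X\to \R^n$.
We show that it has a fixed point.

Fix $i$, and let $P<H$ consist of the matrices $h$ whose $i$-th row vanishes off the diagonal.
Let $\chi(h)$ be the $(i,i)$-entry.
The group $P$ acts on the $i$-th coordinate $L^0(X,\R)$ by $(h\bullet f_i)(hx)=\chi(h)f_i(x)+b_i(h,x)$.
We have $\ker \chi=U\rtimes \SL_{n-1}(\R)$ with $U\simeq \R^{n-1}$, and $b_i$ is an ordinary real cocycle on $\ker \chi$.
Twist the Koopman representation of $\ker \chi$ on $L^2(X)$ by $\exp(\sqrt{-1}\,rb_i)$, $r\in \R$.
As $r\to 0$, the constant function $1$ becomes almost invariant, uniformly on compact sets.
The pair $(\ker \chi,U)$ has relative property (T) (\cite[Section 1.4]{bhv}), and $U$ is normal.
Hence
\[\sup_{h\in U}\Vert \exp(\sqrt{-1}\,rb_i(h,\cdot))-1\Vert_2\to 0\quad \text{as } r\to 0.\]
The characteristic functions of the variables $b_i(h,\cdot)$, $h\in U$, are thus equicontinuous at $0$, so that $b_i$ is tight on $U$.
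By Lemma \ref{lem-tight}, $U$ has a fixed point in $L^0(X,\R)$.

The $U$-fixed points form an affine space over the $U$-invariant functions, and these functions are $H$-invariant by Moore's theorem.
Let $a_i\in H$ be the diagonal matrix with $2^{n-1}$ in the $i$-th place and $1/2$ elsewhere.
It normalizes $U$ and acts on this affine space with linear part $2^{n-1}$.
It therefore has a unique fixed point $f_i$ there.
Any diagonal matrix in $H$ normalizes $U$ and commutes with $a_i$, and hence fixes $f_i$.

It follows that $f=(f_1,\ldots,f_n)\in L^0(X,\R^n)$ is fixed by all diagonal matrices in $H$.
Since $a_i$ has no eigenvalue of modulus $1$, Poincar\'e recurrence shows that $f$ is the only point of $L^0(X,\R^n)$ fixed by $a_i$.
The centralizer of $a_i$ thus fixes $f$.
As $n\geq 3$, these centralizers together contain all elementary matrices, and generate $H$.
\end{proof}

\end{document}
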